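\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{corollary}[theorem]{\sc Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\sc Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\sc Remark}
\def\ot{\otimes}
\def\Rep{\mathrm{Rep}}
\def\Hom{\mathrm{Hom}}
\def\End{\mathrm{End}}
\def\Der{\mathrm{Der}}
\def\rk{\operatorname{rk}}
\def\dist{\operatorname{dist}}
\def\Ah{\widehat{A}}
\def\fa{\mathfrak{a}}
\def\fm{\mathfrak{m}}
\def\fr{\mathfrak{r}}

\begin{document}
\title[Smooth algebras and their representations]{Reconstruction of smooth algebras from their finite-dimensional representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a finitely generated formally smooth algebra over a field, whose elements are separated by finite-dimensional representations. It is proven that $A$ is the algebra of all natural operators on these representations which are Lipschitz for the rank metric. Thus the Kontsevich--Rosenberg representation functor is fully faithful on such algebras. It is also shown that a homomorphism of such algebras which is \'etale on all representation schemes is a universal localization, and that one which is bijective on them is an isomorphism. The proofs rest on the theorem that every finitely presented $A$-module is residually finite-dimensional.
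\end{abstract}
\maketitle

\section{Introduction}
Since the work of Cuntz and Quillen \cite{CQ}, formally smooth algebras have served as coordinate rings of non-commutative manifolds. Ardizzoni, Brzezi\'nski and Menini \cite{ABM} placed them within relative homological algebra: a $k$-algebra $A$ is formally smooth precisely when ${}_AA_k$ is a formally smooth bimodule, that is, when its Hochschild dimension does not exceed one. The link with ordinary geometry is due to Kontsevich and Rosenberg \cite{KR}. They call $A$ {\em smooth} if it is formally smooth and finitely generated, and they study it through the smooth schemes $\Rep_n(A)$ of its $n$-dimensional representations. Their guiding principle is that a structure on $A$ should induce a structure of the same kind on every $\Rep_n(A)$.

This paper is concerned with the opposite direction, from the representations back to the algebra. Elements which vanish in every finite-dimensional representation cannot be recovered. They form an idempotent ideal, and the quotient by it is again smooth (Proposition~\ref{pro:res}). We show that nothing else is lost. For a residually finite-dimensional smooth algebra $A$ over any field, the results are as follows.
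\begin{enumerate}
\item Every finitely presented $A$-module is residually finite-dimensional, and the completion of $A$ along its finite-dimensional quotients is faithfully flat (Theorems~\ref{teo:sep} and \ref{teo:flat}).
\item The elements of $A$ are exactly the matrix-valued functions on representations which respect direct sums and conjugation and are Lipschitz for the rank metric. Neither regularity nor continuity is assumed. Hence $A$, and all homomorphisms from smooth algebras into $A$, can be read off from the representations (Theorem~\ref{teo:rec}, Corollary~\ref{cor:ff}).
\item A homomorphism from a smooth algebra to $A$ is \'etale on all representation schemes if and only if it is a universal localization. The analogues of the Jacobian conjecture and of the Ax--Grothendieck theorem hold for $A$ when the field is algebraically closed or finite (Theorem~\ref{teo:et}, Corollary~\ref{cor:iso}).
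\end{enumerate}

To our knowledge, statements of this type were previously available only for special families. Statement (1) is an analogue of M.~Hall's theorem on free groups \cite{Hall}. For free algebras it goes back to Lewin \cite{Lew} and to Bergman's Nullstellensatz (see \cite{HM}). Related results for free group algebras and path algebras are in \cite{RR} and \cite{AB}, and finite-dimensional approximation over universal localizations of free algebras is the subject of \cite{UL}. The ancestors of (2) are the theorems which recognize a rational series by the finite rank of an associated operator, such as those of \cite{DR} and \cite{Lin} for free groups. For free algebras, the Jacobian conjecture was proven by Dicks and Lewin \cite{DL} and Schofield \cite{Sch}. Pascoe \cite{Pas} related injectivity on matrices to non-degeneracy of derivatives, and Augat \cite{Aug} proved that an injective free polynomial map has a free polynomial inverse. The different question of whether representation schemes detect smoothness itself is studied in \cite{AGV} and \cite{Li}.

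A general smooth algebra has no known normal form, and our proofs use only the lifting property. We first embed a finitely presented module in a finite rank perturbation of a free module. We then copy this perturbation into a large finite-dimensional module. The copy violates the defining relations, but the errors annihilate one another, and formal smoothness removes them in a single step.

\subsection*{Representation-theoretic conventions}
Algebras are associative and unital over a field $k$, $\ot=\ot_k$, and modules are left modules. A subspace is {\em cofinite} if it has finite codimension. An algebra is {\em residually finite-dimensional} (RFD) if its cofinite ideals intersect in zero. We put $\Ah=\varprojlim A/J$, where $J$ runs through the cofinite ideals. The $k$-points of $\Rep_n(A)$ are the $A$-module structures $V$ on $k^n$, and $a_V$ is the matrix by which $a$ acts. The tangent space at $V$ is $\Der(A,\End_k V)$.

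Over a finitely generated algebra, finite-dimensional modules are finitely presented. Hence cofinite submodules of finitely generated modules are finitely generated, and products of cofinite ideals are cofinite.

The space $A\ot A$ carries the outer bimodule structure. For $t=\sum t'\ot t''\in A\ot A$ and an element $u$ of a bimodule we write $t\#u=\sum t'ut''$.

\section{Smooth algebras and their finite-dimensional quotients}
Here we put formal smoothness into the two explicit forms used later, and reduce the study of representations to the RFD case. Throughout the paper $A=F/I$ is a smooth algebra, where $F=k\langle x_1,\dots,x_d\rangle$. The polynomials of degree at most $r$ form a subspace $F_r$, whose image in $A$ is denoted by $A_r$.

\subsection{Derivations and correction of errors}
Formal smoothness means that homomorphisms from $A$ lift along surjections with nilpotent kernel. By \cite{CQ} (see also \cite[Section~1.1]{KR}), this is equivalent to projectivity of the bimodule $\Omega_A=\mathrm{Ker}(A\ot A\to A)$, and it implies that $A$ is left and right hereditary.

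\begin{lemma}\label{lem:delta}
There are derivations $\delta_1,\dots,\delta_d:A\to A\ot A$ such that every derivation $\xi$ from $A$ to a bimodule satisfies
\[
\xi(a)=\textstyle\sum_i\delta_i(a)\#\xi(x_i).
\]
For any element $u$ of a bimodule, $a\mapsto\delta_i(a)\#u$ is a derivation.
\end{lemma}
\begin{proof}
The elements $x_i\ot1-1\ot x_i$ generate $\Omega_A$, so they define a split surjection $(A\ot A)^d\to\Omega_A$. Compose the universal derivation with a section. The last claim holds because $t\mapsto t\#u$ is a bimodule map.
\end{proof}

The projection $F/I^2\to A$ has an algebra section. Thus there are $g_1,\dots,g_d\in I$ such that the endomorphism $\sigma$ of $F$ given by $\sigma(x_i)=x_i+g_i$ satisfies $\sigma(I)\subseteq I^2$. Fix $c_0\geq1$ with all $g_i\in F_{c_0}$, and put $\mathcal R=I\cap F_{c_0}$.

\begin{lemma}\label{lem:newton}
\begin{enumerate}
\item If $I'\supseteq I$ is an ideal of $F$ and $I'/I$ is idempotent, then $I'$ is generated by $I'\cap F_{c_0}$. In particular, $\mathcal R$ generates $I$.
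\item There is $c\geq c_0$ with the following property. If a $d$-tuple $y$ in an algebra satisfies $f(y)h(y)f'(y)=0$ for all $f,f'\in\mathcal R$ and $h\in F_c$, then $x_i\mapsto y_i+g_i(y)$ defines a homomorphism on $A$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Since $I'=I+I'^2$ and $\sigma(I')\subseteq I'$, we have $\sigma(I')\subseteq I'^2$.

We use a Schreier basis of $I'$ (cf.\ \cite{Lew}). Order words by length and then lexicographically. Among the leading words of elements of $I'$, take those having no proper prefix which is also such a leading word. For each of them choose an element $u_\lambda\in I'$ with that leading word. The $u_\lambda$ generate $I'$ as a right ideal, and non-zero terms of a sum $\sum u_\lambda h_\lambda$ have distinct leading words. Thus the degree of such a sum is the largest degree of a term. Moreover $I'^2=\sum u_\lambda I'$.

Let $w\in I'$ have degree $n>c_0$, and let $\partial$ be the derivation of $F$ with $\partial x_i=g_i$. Then $\sigma(w)\equiv w+\partial w$ modulo $I^2$. Therefore
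\[
w+\partial w=\textstyle\sum u_\lambda h_\lambda,\qquad h_\lambda\in I',\quad \deg u_\lambda+\deg h_\lambda\leq n+c_0<2n.
\]
Each term has a factor in $I'\cap F_{n-1}$, and $\partial w$ lies in the ideal generated by the $g_i$. The claim follows by induction on $n$.

(2) The finite-dimensional space $\sigma(\mathcal R)$ lies in $I^2=F\mathcal RF\mathcal RF$. Choose $c$ so that it lies in $F\mathcal RF_c\mathcal RF$.
\end{proof}

\subsection{The residual ideal}
Let $\fr(A)$ be the intersection of the cofinite ideals of $A$. The algebras $A$ and $A/\fr(A)$ have the same finite-dimensional modules.

\begin{proposition}\label{pro:res}
The ideal $\fr(A)$ is idempotent, and $A/\fr(A)$ is smooth and RFD. Furthermore, $\fr(A)=\bigcap_j\fm^j$ for the annihilator $\fm$ of a suitable finite-dimensional semisimple module.
\end{proposition}
\begin{proof}
For a finite-dimensional semisimple module $M$ with annihilator $\fm$, put $\fa_M=\bigcap_j\fm^j$. If $P$ is a projective right module, then $\bigcap_jP\fm^j=P\fa_M$, as one sees by reducing to free modules. The same holds on the other side. Since $A$ is hereditary, we may apply this first to $\fm^i$ and then to $\fa_M$. We obtain
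\[
\fm^i\fa_M=\fa_M,\qquad \fa_M^2=\textstyle\bigcap_i\fm^i\fa_M=\fa_M .
\]
By Lemma~\ref{lem:newton}, $\fa_M$ is generated by $\fa_M\cap A_{c_0}$. Choose $M$ for which this space has the least dimension. Then $\fa_M=\fa_{M\oplus M'}\subseteq\fa_{M'}$ for all $M'$. Every cofinite ideal contains some $\fa_{M'}$, and each $\fm^j$ is cofinite. Hence $\fa_M=\fr(A)$.

Finally, let $N$ be a nilpotent ideal of an algebra $S$. A homomorphism $A/\fr(A)\to S/N$ gives a lift $A\to S$ which sends $\fr(A)$ into $N$. This lift kills $\fr(A)$, because $\fr(A)$ is idempotent.
\end{proof}

\section{Finitely presented modules}
This section contains the separation theorem on which the rest of the paper depends. For use in Section~\ref{sec:et} we allow coefficients in an arbitrary division $k$-algebra $D$, and write $A_D=A\ot D$.

Let $P=A_D^b$ and $P_j=(A_j\ot D)^b$. We say that $E=P/L$ is {\em presented in degree $r$} if $L$ is generated by $L\cap P_r$. A finitely presented module is presented in every sufficiently large degree. Let $\pi:P\to E$ be the projection, put $E_j=\pi(P_j)$, and let $e_1,\dots,e_b$ be the images of the free generators. Choose a $D$-linear section $s$ of $\pi$ with $s(E_j)\subseteq P_j$ for all $j$. Then
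\[
\xi:A\to\Hom_D(E,L),\qquad \xi(a)=as-sa,
\]
is a derivation. Given $r$, fix $r'\geq r$ such that $\delta_i(A_r)\subseteq A\ot A_{r'}$ for all $i$.

\begin{lemma}\label{lem:split}
Suppose that $E$ is presented in degree $r$. Let $p\in\End_D(E)$ be the identity on $E_{r'}$, and put
\[
\xi_p(a)=\textstyle\sum_i\delta_i(a)\#\big(\xi(x_i)\,p\big),\qquad a*v=av-\xi_p(a)\pi(v).
\]
Then $*$ is an $A_D$-module structure on $P$, and there is an injective homomorphism $\iota:E\to(P,*)$ such that $\pi\iota=\mathrm{Id}_E$ and $\iota=s$ on $E_r$.
\end{lemma}
\begin{proof}
The map $\xi_p$ is a derivation with values in $\Hom_D(E,L)$, and $\pi(L)=0$. Hence $*$ is an action, for which $\pi$ is a homomorphism. Let $a\in A_r$. By Lemma~\ref{lem:delta} and the choice of $r'$, we have $\xi_p(a)e_l=\xi(a)e_l$, that is,
\[
a*s(e_l)=s(ae_l).
\]
So the elements $s(e_l)$ of $(P,*)$ satisfy the defining relations of $E$. Define $\iota$ by $\iota(e_l)=s(e_l)$.
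\end{proof}

\begin{theorem}\label{teo:sep}
Let $A$ be smooth and RFD. For every $r$ there is a constant $C$ with the following property. If $D$ is a division algebra and $E$ is an $A_D$-module presented in degree $r$ on $b$ generators, then there is a homomorphism of $A_D$-modules $E\to V$ which is injective on $E_r$, with $\dim_DV\leq Cb$.

In particular, any finite-dimensional subspace of a finitely presented $A$-module embeds in a finite-dimensional quotient module.
\end{theorem}
\begin{proof}
Apply Lemma~\ref{lem:split} with $p$ a projection onto $E_{r'}$. Then $x_i$ acts on $(P,*)$ by an operator $x_i'=x_i+\kappa_i$, where $\kappa_i=-\xi_p(x_i)\pi$. Since $\xi(x_l)(E_{r'})\subseteq P_{r'+1}$, the images of the $\kappa_i$ lie in $P_t$ for some $t\geq r$ which depends only on $r$. Thus $x_i'P_j\subseteq P_{j+1}$ for $j\geq t$.

Let $c$ be as in Lemma~\ref{lem:newton}, and choose a cofinite ideal $J$ with $J\cap A_{t+3c}=0$. Put $C=\dim A/J$ and $V=(A/J\ot D)^b$. The projection $q:P\to V$ is injective on $P_{t+3c}$, so there is a $D$-linear map $\rho:V\to P$ such that $\rho q$ is the identity on $P_{t+3c}$. Define $D$-linear operators on $V$ by
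\[
y_i=x_i+q\kappa_i\rho .
\]
Then $y_iq=qx_i'$ on $P_{t+3c}$. Consequently
\[
h(y)\,q=q\,h(x')\ \mbox{ on } P_{t+2c},\qquad\mbox{for all } h\in F_c. \eqno{(*)}
\]

Let $f\in\mathcal R$. Since $f(x')=0$, the identity $(*)$ shows that $f(y)$ vanishes on $q(P_{t+2c})$. On the other hand, for every word,
\[
y_{i_1}\cdots y_{i_m}-x_{i_1}\cdots x_{i_m}=\textstyle\sum_l x_{i_1}\cdots x_{i_{l-1}}\,q\kappa_{i_l}\rho\,y_{i_{l+1}}\cdots y_{i_m}.
\]
As $f(x)=0$ on $V$, the image of $f(y)$ lies in $q(P_{t+c})$. By $(*)$, each $h(y)$ with $h\in F_c$ maps $q(P_{t+c})$ into $q(P_{t+2c})$. Therefore
\[
f(y)h(y)f'(y)=0,\qquad\mbox{for all } f,f'\in\mathcal R,\ h\in F_c .
\]

By Lemma~\ref{lem:newton}, the operators $z_i=y_i+g_i(y)$ define a new $A_D$-module structure on $V$. Since $g_i\in\mathcal R$, we have $z_iq=qx_i'$ on $P_{t+2c}$. This space contains $\iota(E_r)$, so $a(z)\,q\iota(e_l)=q\iota(ae_l)$ for all $a\in A_r$. Thus $e_l\mapsto q\iota(e_l)$ respects the defining relations of $E$. The resulting homomorphism $E\to(V,z)$ agrees with $q\iota$ on $E_r$, and is therefore injective there.
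\end{proof}

For a cyclic module, Theorem~\ref{teo:sep} is a Nullstellensatz: $a\in Aa_1+\dots+Aa_m$ if and only if $a$ kills every vector of a finite-dimensional module which is killed by $a_1,\dots,a_m$. Lewin's theorem on modules over free algebras also extends.

\begin{corollary}
Over a smooth RFD algebra, every finitely presented module has a cofinite projective submodule.
\end{corollary}
\begin{proof}
Choose a cofinite submodule $E'$ with $E'\cap E_{r'}=0$, and apply Lemma~\ref{lem:split} with a map $p$ which vanishes on $E'$. Then each $\xi_p(a)$ vanishes on $E'$, so the two actions agree on $\pi^{-1}(E')$. Thus $\iota$ embeds $E'$ in a free module over a hereditary algebra.
\end{proof}

\begin{theorem}\label{teo:flat}
If $A$ is smooth and RFD, then $\Ah$ is faithfully flat over $A$ on both sides, and
\[
A=\{\varphi\in\Ah\mid \varphi\ot_A1=1\ot_A\varphi\mbox{ in }\Ah\ot_A\Ah\}.
\]
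\end{theorem}
\begin{proof}
Inverse limits of finite-dimensional spaces are exact. Hence $\Ah\ot_AE\simeq\varprojlim E/JE$ for every finitely presented $E$.

Let $L$ be a finitely generated left ideal. It is projective, so finitely presented. For a cofinite ideal $J$, the module $A/JL$ is finitely presented and $L/JL$ is finite-dimensional. Theorem~\ref{teo:sep} gives a cofinite ideal $J'$ with $J'\cap L\subseteq JL$. It follows that $\varprojlim L/JL\to\Ah$ is injective. Thus $\Ah$ is a flat right module.

By Theorem~\ref{teo:sep}, the map $E\to\Ah\ot_AE$ is injective for finitely presented $E$. Passing to direct limits, it is injective for all $E$. This proves faithfulness, and the other side follows by considering $A^{op}$. Finally, if $\varphi\ot_A1=1\ot_A\varphi$, then the class of $\varphi$ in $E=\Ah/A$ maps to zero in $\Ah\ot_AE$. Hence $\varphi\in A$.
\end{proof}

In the language of \cite[Section~2.1.2]{KR}, the coring $\Ah\ot_A\Ah$ is therefore a cover, and its comodules are equivalent to $A$-modules.

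\section{Reconstruction}
We now identify $A$ inside the algebra of all natural operators on its representations.

\begin{definition}
The {\em rank metric} on $\Rep_n(A)(k)$ is
\[
\dist(V,V')=\textstyle\sum_i\rk\big((x_i)_V-(x_i)_{V'}\big).
\]
A {\em natural operator} is a family of maps $\Rep_n(A)(k)\to M_n(k)$, $V\mapsto\varphi_V$, $n\geq1$, which respects direct sums and conjugation (cf.\ \cite{KVV}). It is {\em Lipschitz} if there is a constant $C$, independent of $n$, such that $\rk(\varphi_V-\varphi_{V'})\leq C\dist(V,V')$ for all $V,V'$.
\end{definition}

A linear map $u:M\to N$ is a module map exactly when conjugation by $\left(\begin{smallmatrix}1&u\\0&1\end{smallmatrix}\right)$ fixes $N\oplus M$. So a natural operator commutes with all module maps. On $A/J$ it is then a left multiplication, and it is determined by its values on these modules. Thus the natural operators are the elements of $\Ah$.

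\begin{theorem}\label{teo:rec}
Let $A$ be a smooth algebra and let $\varphi$ be a natural operator. Then the conditions below are equivalent.
\begin{enumerate}
\item[(a)] There is $a\in A$ such that $\varphi_V=a_V$ for all $V$.
\item[(b)] $\varphi$ is Lipschitz.
\item[(c)] There is $C$ such that $\rk(\varphi_V-\varphi_{V'})\leq C\dist(V,V')$ whenever $V$ is upper triangular with two diagonal blocks and $V'$ is its block diagonal part.
\end{enumerate}
Hence the algebra of Lipschitz natural operators is $A/\fr(A)$.
\end{theorem}
\begin{proof}
(a) $\Rightarrow$ (b) The generators $x_i$ are Lipschitz, and sums and products of Lipschitz operators are Lipschitz. The implication (b) $\Rightarrow$ (c) is trivial.

(c) $\Rightarrow$ (a) By Proposition~\ref{pro:res} we may assume that $A$ is RFD. Put
\[
\Ah\,\widehat\ot\,\Ah=\varprojlim\,(A/J\ot A/J).
\]
This is the space of bilinear forms on $A^\circ=\bigcup_J(A/J)^*$. Since $\Ah=(A^\circ)^*$, the forms of finite rank make up the subspace $\Ah\ot\Ah$. As $\delta_i(J^2)\subseteq J\ot A+A\ot J$, each $\delta_i$ extends to a continuous map $\Ah\to\Ah\,\widehat\ot\,\Ah$. We claim that $\delta_i(\varphi)$ has finite rank.

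Fix $i$ and $J$. Consider the left modules $N=A/J$ and $M=(A/J)^*$, where $(a\mu)(b)=\mu(ba)$. Let $u:M\to N$ be the map $u(\mu)=\mu(1)1$. For $t=\sum t'\ot t''$ we have
\[
(t\#u)(\mu)=\textstyle\sum\mu(t'')\,t'.
\]
So the rank of $t\#u$ is the rank of the image of the tensor $t$ in $A/J\ot A/J$. Define a module $V$ by
\[
a_V=\begin{pmatrix}a_N&\delta_i(a)\#u\\0&a_M\end{pmatrix},
\]
and let $V'=N\oplus M$. Then $\dist(V,V')\leq C'$, where $C'$ is the sum over $l$ of the ranks of the tensors $\delta_i(x_l)$. This number does not depend on $J$. The only non-zero block of $\varphi_V-\varphi_{V'}$ is $\delta_i(\varphi)\#u$. By (c), the form $\delta_i(\varphi)$ has rank at most $CC'$ on every $(A/J)^*$, which proves the claim.

Write $\delta_i(\varphi)$ as a finite sum $\sum_l\varphi'_{il}\ot\varphi''_{il}$ in $\Ah\ot\Ah$. Apply Lemma~\ref{lem:delta} to the derivation $a\mapsto a\ot1-1\ot a$. By continuity,
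\[
\varphi\ot1-1\ot\varphi=\textstyle\sum_{i,l}\big(\varphi'_{il}x_i\ot\varphi''_{il}-\varphi'_{il}\ot x_i\varphi''_{il}\big).
\]
Both sides belong to $\Ah\ot\Ah$, and the right hand side vanishes in $\Ah\ot_A\Ah$. Theorem~\ref{teo:flat} now gives $\varphi\in A$.
\end{proof}

By (a) $\Rightarrow$ (b), a change of generators alters the rank metric only by bounded factors, so the next notion is intrinsic. For smooth algebras $A$ and $B$, a {\em Lipschitz morphism} $\Rep(B)\to\Rep(A)$ is a family of maps $\Phi_n:\Rep_n(B)(k)\to\Rep_n(A)(k)$ which respects direct sums and conjugation and has a common Lipschitz constant.

\begin{corollary}\label{cor:ff}
Let $A$ and $B$ be smooth, and let $B$ be RFD. Restriction of scalars is a bijection from the homomorphisms $A\to B$ to the Lipschitz morphisms $\Rep(B)\to\Rep(A)$. In particular, two smooth RFD algebras are isomorphic if and only if there are mutually inverse Lipschitz morphisms between their representation spaces.
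\end{corollary}
\begin{proof}
A homomorphism induces a Lipschitz morphism, and is determined by it because $B$ is RFD. Conversely, a Lipschitz morphism $\Phi$ defines a homomorphism $A\to\widehat B$, which sends $a$ to the natural operator $V\mapsto a_{\Phi(V)}$. The images of the $x_i$ are Lipschitz, so they lie in $B$ by Theorem~\ref{teo:rec}.
\end{proof}

\begin{remark}
The Lipschitz condition cannot be replaced by regularity. Let $A=k\langle x,y\rangle$, and let $S_m$ be the standard polynomial in $m$ variables. By the Amitsur--Levitzki theorem, $\sum_{m\geq1}S_{2m}(y,xy,\dots,x^{2m-1}y)$ is a finite sum on each $\Rep_n(A)$. It is a regular natural operator which does not belong to $A$.
\end{remark}

\section{\'Etale morphisms}\label{sec:et}
The purpose of this section is to recognize localizations and isomorphisms by their effect on representation schemes. This requires an invertibility criterion over a tensor product of two smooth algebras. For free algebras such a criterion is a key step in \cite{Aug}. Here it is deduced from Theorem~\ref{teo:sep}.

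Call a division algebra $D$ {\em specializable} if every finite system of non-commutative polynomial equations over $k$ which has a solution in $D$ also has a solution in a non-zero finite-dimensional $k$-algebra.

\begin{lemma}\label{lem:emb}
A non-zero smooth RFD algebra $B$ embeds in $M_m(D)$ for some $m$ and some specializable division algebra $D$.
\end{lemma}
\begin{proof}
By Proposition~\ref{pro:res} there is a semisimple module $M$, of dimension $m$ say, whose annihilator satisfies $\bigcap_j\fm^j=0$. Let $\xi_1,\dots,\xi_l$ span $\Der(B,\End_kM)$, with $l\geq2$, and let $T=k\langle\!\langle t_1,\dots,t_l\rangle\!\rangle$. The formula $b\mapsto b_M\ot 1+\sum\xi_i(b)\ot t_i$ defines a homomorphism modulo terms of degree two. By formal smoothness it lifts to a homomorphism $\theta:B\to\End_kM\ot T$.

Let $\Lambda$ be a finite-dimensional local algebra with residue field $k$. Every homomorphism $\psi:B\to\End_kM\ot\Lambda$ lifting $M$ is induced from $\theta$ by a substitution of elements of the radical for the $t_i$. Indeed, let $\mathfrak n$ be the last non-zero power of the radical. By induction some substitution gives $\psi$ modulo $\mathfrak n$. The difference is a derivation $\sum\xi_i\ot n_i$ with $n_i\in\mathfrak n$, and we add $n_i$ to the value of $t_i$.

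Take for $\Lambda$ the upper triangular matrices with constant diagonal. We find that $\mathrm{Ker}\,\theta$ kills every module which has a finite filtration with all factors isomorphic to $M$. The composition factors of $B/\fm^j$ are summands of $M$, so $B/\fm^j$ is a summand of such a module. Hence $\theta$ is injective.

It remains to embed $T$ in a specializable division algebra. By a theorem of Amitsur (see \cite[Section~3.2]{Row}), generic $n\times n$ matrices $X_1,\dots,X_l$ lie in a division algebra $\Delta_n\subseteq M_n(K_n)$, where $K_n$ is a field extension of $k$. The substitution $t_i\mapsto sX_i$ maps $T$ to the division algebra $\Delta_n(\!(s)\!)$. Since $n\times n$ generic matrices satisfy no identity of degree less than $2n$, a non-zero series has non-zero image for all large $n$. So $T$ embeds in a non-principal ultraproduct $D$ of the $\Delta_n(\!(s)\!)$. A finite system solvable in $D$ is solvable in some $M_n\big(K_n(\!(s)\!)\big)$. By Hilbert's Nullstellensatz it is then solvable in $M_n(k')$ for a finite extension $k'$ of $k$.
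\end{proof}

\begin{proposition}\label{pro:inv}
Let $A$ and $B$ be smooth RFD algebras, and let $h$ be a map between finitely generated projective $A\ot B$-modules. If $h$ becomes an isomorphism over $A/J\ot B/J'$ for all cofinite ideals $J$ and $J'$, then $h$ is an isomorphism.
\end{proposition}
\begin{proof}
We may assume that $A,B\neq0$. Embed $B$ in $R=M_m(D)$ as in Lemma~\ref{lem:emb}. The cokernel $E$ of $h$ is finitely presented and has no non-zero finite-dimensional quotient. We claim that $R\ot_BE=0$.

Suppose not. Since $A\ot R=M_m(A_D)$, Theorem~\ref{teo:sep} and Morita equivalence give a non-zero quotient of $R\ot_BE$ of finite dimension over $D$. It can be written as the space $M_{m\times n}(D)$, with the action
\[
(a\ot b)\,v=b\,v\,\alpha(a)
\]
for an anti-homomorphism $\alpha:A\to M_n(D)$. The images $v_1,\dots,v_p$ of the generators of $E$ are not all zero.

Now regard as unknowns the entries of the $v_i$ and of the matrices representing the generators of $A$ and $B$. By Lemma~\ref{lem:newton}, both algebras are finitely presented. So the relations of $A$, $B$ and $E$ form a finite system of equations, which is solved in $D$. Add an unknown and equations saying that it is inverse to a chosen non-zero entry of some $v_i$. The system has a solution in a non-zero finite-dimensional algebra $S$. This gives a non-zero homomorphism from $E$ to the finite-dimensional $A\ot B$-module $M_{m\times n}(S)$, a contradiction.

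Thus $h$ is surjective over $A\ot R$. The same argument for the opposite algebras shows that the dual of $h$ is surjective over $A\ot R$. Hence $h$ is invertible over $A\ot R$. By symmetry it is invertible over $R'\ot B$ for some algebra $R'\supseteq A$.

Represent the two projective modules by idempotent matrices over $A\ot B$, and the maps between them by matrices. The two inverses of $h$ coincide over $R'\ot R$. Their entries therefore lie in $(A\ot R)\cap(R'\ot B)=A\ot B$.
\end{proof}

Recall that the {\em universal localization} $A\to A_\Sigma$ at a set $\Sigma$ of maps between finitely generated projective modules is the universal homomorphism which makes these maps invertible \cite{Sch}. We use the following theorem of Krause and \v S\v tov\'\i\v cek \cite[Theorem~6.1]{KS}: a ring epimorphism $A\to B$ with $A$ hereditary and $\mathrm{Tor}_1^A(B,B)=0$ is a universal localization.

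\begin{theorem}\label{teo:et}
Let $f:A\to B$ be a homomorphism of smooth algebras, where $B$ is RFD, and let $f_n:\Rep_n(B)\to\Rep_n(A)$ be the induced morphisms. Then the conditions below are equivalent.
\begin{enumerate}
\item[(a)] Every $f_n$ is an open immersion.
\item[(b)] Every $f_n$ is \'etale.
\item[(c)] For all finite-dimensional $B$-modules $M$ and $N$, restriction is a bijection $\Der(B,\Hom_k(M,N))\to\Der(A,\Hom_k(M,N))$.
\item[(d)] The canonical map $h:B\ot_A\Omega_A\ot_AB\to\Omega_B$ is an isomorphism.
\item[(e)] $f$ is the universal localization of $A$ at a finite set.
\end{enumerate}
\end{theorem}
\begin{proof}
The implication (a) $\Rightarrow$ (b) is clear. For (b) $\Rightarrow$ (c), note that the map in (c) is a direct summand of the tangent map of $f_n$ at $N\oplus M$.

(c) $\Rightarrow$ (d) The source and the target of $h$ are finitely generated projective modules over $B\ot B^{op}$. For a cofinite ideal $J$ of $B$, take $M=B/J$ and $N=(B/J)^*$. Then $\Hom_k(M,N)\simeq(B/J\ot B/J)^*$, and the map in (c) is the transpose of the reduction of $h$ modulo $J\ot B+B\ot J$. Hence Proposition~\ref{pro:inv} applies.

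(d) $\Rightarrow$ (e) The sequence defining $\Omega_A$ yields an exact sequence
\[
0\to\mathrm{Tor}_1^A(B,B)\to B\ot_A\Omega_A\ot_AB\to B\ot B\to B\ot_AB\to0 .
\]
By (d), $\mathrm{Tor}_1^A(B,B)=0$ and the multiplication $B\ot_AB\to B$ is bijective. The latter says that $f$ is an epimorphism. Thus $B=A_\Sigma$ for some $\Sigma$. Now $B$ is finitely presented, $A$ is finitely generated, and $A_\Sigma$ is the direct limit of the $A_{\Sigma'}$ with $\Sigma'\subseteq\Sigma$ finite. So some $A_{\Sigma'}\to B$ has a section compatible with the maps from $A$. This section is an inverse, because $A\to A_{\Sigma'}$ is an epimorphism.

(e) $\Rightarrow$ (a) The scheme $\Rep_n(A_\Sigma)$ is the locus in $\Rep_n(A)$ where finitely many maps of vector bundles are invertible.
\end{proof}

\begin{corollary}\label{cor:iso}
Let $f:A\to B$ be a homomorphism of smooth RFD algebras.
\begin{enumerate}
\item If every $f_n$ is bijective on $k$-points, then $f$ is an isomorphism.
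\item Let $A=B$, and let $k$ be algebraically closed or finite. If every $f_n$ is injective on $k$-points, or if every $f_n$ has injective tangent maps at all $k$-points, then $f$ is an automorphism.
\end{enumerate}
\end{corollary}
\begin{proof}
The reductions use triangular matrices, as in \cite{Pas}.

(1) Let $u:M\to N$ be an $A$-linear map of finite-dimensional $B$-modules. Conjugation by $\left(\begin{smallmatrix}1&u\\0&1\end{smallmatrix}\right)$ fixes the restriction of $N\oplus M$ to $A$. By injectivity it fixes $N\oplus M$, so $u$ is $B$-linear. Hence restriction is an isomorphism between the categories of finite-dimensional modules, and $f$ induces an isomorphism $\Ah\simeq\widehat B$. In particular, $f$ is injective.

Derivations with values in $\Hom_k(M,N)$ are the same as upper triangular module structures with diagonal blocks $N$ and $M$. Thus condition (c) of Theorem~\ref{teo:et} holds, and $f$ is an epimorphism. Every $b\in B$ then satisfies $b\ot_A1=1\ot_Ab$ in $B\ot_AB$, and so in $\Ah\ot_A\Ah$. By Theorem~\ref{teo:flat}, $b\in A$.

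(2) Suppose that the tangent maps are injective, and let $M$ and $N$ be module structures on $k^n$ with the same restriction along $f$. Then $b\mapsto b_N-b_M$ is a derivation with values in $\Hom_k(M,N)$ which vanishes on the image of $f$. It defines a tangent vector at $N\oplus M$ killed by $f_{2n}$, so $M=N$. In both cases, therefore, every $f_n$ is injective on $k$-points. It is then bijective, by counting if $k$ is finite and by the Ax--Grothendieck theorem \cite{Ax} if $k$ is algebraically closed. Now apply (1).
\end{proof}

\begin{remark}
Formal smoothness is essential in these results. In characteristic zero, $U(\mathfrak{sl}_2)$ is RFD and all its representation schemes are smooth, but a simple Verma module violates Theorem~\ref{teo:sep}. Bridson and Grunewald \cite{BG} constructed proper inclusions of finitely presented residually finite groups which induce equivalences of representation categories. Their group algebras violate Corollary~\ref{cor:iso}(1).

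The RFD hypothesis cannot be dropped either. The Leavitt algebras are smooth and have no non-zero finite-dimensional modules, so that $\fr(A)=A$. The present paper does not decide whether this can happen for a non-zero stably finite smooth algebra.
\end{remark}

\begin{thebibliography}{99}
\bibitem{AB} P.~Ara and M.~Brustenga, {\em Module theory over Leavitt path algebras and $K$-theory}, J. Pure Appl. Algebra 214 (2010).
\bibitem{ABM} A.~Ardizzoni, T.~Brzezi\'nski and C.~Menini, {\em Formally smooth bimodules}, J. Pure Appl. Algebra 212 (2008).
\bibitem{AGV} A.~Ardizzoni, F.~Galluzzi and F.~Vaccarino, {\em A new family of algebras whose representation schemes are smooth}, arXiv:1307.4304.
\bibitem{Aug} M.~Augat, {\em The free Grothendieck theorem}, Proc. London Math. Soc. 118 (2019).
\bibitem{Ax} J.~Ax, {\em The elementary theory of finite fields}, Ann. of Math. 88 (1968).
\bibitem{BG} M.~R.~Bridson and F.~J.~Grunewald, {\em Grothendieck's problems concerning profinite completions and representations of groups}, Ann. of Math. 160 (2004).
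\bibitem{CQ} J.~Cuntz and D.~Quillen, {\em Algebra extensions and nonsingularity}, J. Amer. Math. Soc. 8 (1995).
\bibitem{DL} W.~Dicks and J.~Lewin, {\em A Jacobian conjecture for free associative algebras}, Comm. Algebra 10 (1982).
\bibitem{DR} G.~Duchamp and C.~Reutenauer, {\em Un crit\`ere de rationalit\'e provenant de la g\'eom\'etrie non commutative}, Invent. Math. 128 (1997).
\bibitem{Hall} M.~Hall, Jr., {\em Coset representations in free groups}, Trans. Amer. Math. Soc. 67 (1949).
\bibitem{HM} J.~W.~Helton and S.~McCullough, {\em A Positivstellensatz for non-commutative polynomials}, Trans. Amer. Math. Soc. 356 (2004).
\bibitem{KVV} D.~S.~Kaliuzhnyi-Verbovetskyi and V.~Vinnikov, {\em Foundations of Free Noncommutative Function Theory}, Amer. Math. Soc., 2014.
\bibitem{KR} M.~Kontsevich and A.~Rosenberg, {\em Noncommutative smooth spaces}, arXiv:math/9812158.
\bibitem{KS} H.~Krause and J.~\v S\v tov\'\i\v cek, {\em The telescope conjecture for hereditary rings via Ext-orthogonal pairs}, Adv. Math. 225 (2010).
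\bibitem{Lew} J.~Lewin, {\em Free modules over free algebras and free group algebras: the Schreier technique}, Trans. Amer. Math. Soc. 145 (1969).
\bibitem{Li} G.~Li, {\em Derived representation schemes with arbitrary coefficients and associative smoothness}, arXiv:2607.19654.
\bibitem{Lin} P.~A.~Linnell, {\em A rationality criterion for unbounded operators}, J. Funct. Anal. 171 (2000).
\bibitem{Pas} J.~E.~Pascoe, {\em The inverse function theorem and the Jacobian conjecture for free analysis}, Math. Z. 278 (2014).
\bibitem{RR} A.~Rosenmann and S.~Rosset, {\em Ideals of finite codimension in free algebras and the fc-localization}, Pacific J. Math. 162 (1994).
\bibitem{Row} L.~H.~Rowen, {\em Polynomial Identities in Ring Theory}, Academic Press, 1980.
\bibitem{Sch} A.~H.~Schofield, {\em Representations of Rings over Skew Fields}, Cambridge University Press, 1985.
\bibitem{UL} {\em Finite-dimensional approximation over universal localizations of free algebras, with applications to subspace configurations}, arXiv:2612.46277.
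\end{thebibliography}
\end{document}
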